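\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,paralist}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\sd}{\mathrm{sd}\,}
\newcommand{\eps}{\varepsilon}

\title{Linear subdivisions can destroy collapsibility in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
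Hudson asked whether a simplicial collapse survives every linear subdivision. By a theorem of Chillingworth, it does in dimension at most $3$. We show that the answer is negative in all remaining dimensions: for each $d\ge4$, some linear triangulation of the $d$-simplex leaves one facet undivided and does not collapse to the union of the other facets. We deduce that a $4$-dimensional cone can have a non-collapsible linear subdivision. The examples come from geodesic triangulations of the $3$-sphere on which every discrete Morse function has many critical cells.
\end{abstract}

\section{Introduction}

Whether a complex collapses depends on how it is triangulated. Stellar subdivisions do no harm \cite[Ch.~II]{Hudson}. Arbitrary changes of triangulation do, as Bing's knotted $3$-balls show \cite{Bing64}. Between these two extremes lie the linear subdivisions, in which each simplex is cut into straight simplices. They are the subject of a question from 1969.

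\begin{problem}[{Hudson \cite[p.~44]{Hudson}}]\label{prb:hudson}
Suppose that a simplicial complex $C$ collapses to a subcomplex $C'$. Let $D$ be a linear subdivision of $C$, and let $D'$ be the part of $D$ that subdivides $C'$. Must $D$ collapse to $D'$?
\end{problem}

The answer is yes when $\dim C\le3$, by the work of Chillingworth \cite{Chil}. In higher dimensions, Adiprasito and Benedetti \cite{AB} proved that the barycentric subdivision $\sd D$ always collapses to $\sd D'$. They left open whether the extra subdivision is needed. We show that it is needed from dimension $4$ on, already when $C$ is a simplex and the collapse consists of one step.

The difficulty lies in spherical geometry. The link of an interior vertex of a triangulated $4$-simplex is a geodesic triangulation of $S^3$. Now $S^3$ contains finite systems of geodesic segments in which each endpoint of each segment is an interior point of another segment. Euclidean space contains no such system, as one sees by looking at an extreme point of the convex hull. We widen the segments of one such system to narrow bands, and surround the bands by tubes. The tubes fit together into a branched surface, somewhat like Bing's house, which is a $2$-cycle with twisted coefficients in the complement of the boundary of the bands.

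The point is that this cycle stays away from all vertices. This allows $m^2$ disjoint copies of it to be supported by a geodesic graph with only $128m$ vertices. On the other hand, a collapse would bound the number of independent cycles by the number of vertices. Bounds of this kind go back to Lickorish \cite{Lick} and were developed by Benedetti and Ziegler \cite{BZ,Ben}.

\begin{mainthm}\leavevmode
\begin{compactenum}[\rm (1)]
\item \emph{(Theorem~\ref{thm:hudson})} For each $d\ge4$ there are a linear subdivision $D$ of the $d$-simplex and a facet $F$ of the simplex, not subdivided in $D$, such that $D$ does not collapse to $\partial D-F$. Hence Hudson's problem has a positive answer for all complexes of dimension $d$ if and only if $d\le3$.
\item \emph{(Theorem~\ref{thm:cone})} There is a $4$-dimensional simplicial cone with a non-collapsible linear subdivision. In fact, there are such subdivisions, of arbitrarily large size, on which every discrete Morse function has at least a fixed positive fraction of the faces critical.
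\item \emph{(Theorem~\ref{thm:fan})} For each $k$ there is a geodesic triangulation of $S^3$ on which every discrete Morse function has at least $k$ critical edges.
\end{compactenum}
\end{mainthm}

A related conjecture of Lickorish \cite[Problem~5.5]{Kirby} says that every linear subdivision of a simplex collapses to a point. We do not decide it here, since the complexes in (1) do collapse to a point (Remark~\ref{rem:coll}). What fails in dimension $4$ is the relative form of that statement, which is the form established after one subdivision in \cite{AB}.

\section{Preliminaries}

\subsection{Geometric complexes and geodesic graphs}

All complexes are finite. A \emph{linear subdivision} of a geometric simplicial complex $C$ is a geometric simplicial complex with the same underlying space, each of whose faces lies in a face of $C$. We write $\Lk(v,C)$ for the link of a vertex, $\ast$ for the join, and $C-F$ for the result of removing a facet $F$ from $C$ while keeping its proper faces.

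We view $S^3$ as the set of rays from the origin of $\R^4$. A segment that misses the origin projects to a geodesic arc of $S^3$, and invertible linear maps act on $S^3$. A \emph{geodesic graph} is a graph embedded in $S^3$ whose edges are projections of segments. A \emph{geodesic triangulation} of $S^3$ is one whose faces are projections of simplices; this is the same thing as a complete simplicial fan in $\R^4$.

\subsection{Collapses and matchings}

An \emph{elementary collapse} removes two faces $\sigma\subset\tau$, where $\tau$ is the only face strictly containing $\sigma$. A complex \emph{collapses} to a subcomplex if a sequence of elementary collapses leads to that subcomplex. It is \emph{collapsible} if it collapses to a vertex.

A \emph{matching} on a regular cell complex is a set of disjoint pairs $(\sigma,\tau)$ of nonempty cells, with $\sigma$ a facet of $\tau$. Unmatched cells are \emph{critical}. Direct the edges of the Hasse diagram upwards if they belong to the matching, and downwards otherwise. The matching is \emph{acyclic} if this creates no directed cycle. Acyclic matchings are equivalent to discrete Morse functions, and we use two standard facts about them \cite{Forman,Chari}.
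\begin{compactitem}
\item The pairs removed in a collapse of $C$ to $C'$ form an acyclic matching on $C$, whose critical faces are exactly the faces of $C'$.
\item A regular cell complex with an acyclic matching is homotopy equivalent to a CW complex with one $i$-cell for each critical $i$-cell.
\end{compactitem}

\begin{lemma}\label{lem:link}
Let $M$ be an acyclic matching on a simplicial complex $C$, and let $v$ be a vertex. The pairs $(\sigma,\tau)$ of nonempty faces of $\Lk(v,C)$ with $(v\ast\sigma,v\ast\tau)\in M$ form an acyclic matching on $\Lk(v,C)$. An edge $e$ is critical for it if and only if $v\ast e$ is critical for $M$ or is matched by $M$ with $e$.
\end{lemma}

\begin{proof}
The directed Hasse diagram of the link is a subdiagram of that of $C$. Among the facets and cofacets of $v\ast e$, only $e$ is not the join of $v$ with a nonempty face of the link.
\end{proof}

\subsection{Twisted homology}

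Let $G$ be a one-dimensional mod $2$ cycle in $S^3$, for instance an \emph{even} graph, that is, a graph in which all degrees are even. Each loop in $S^3\setminus G$ has a linking number with $G$ in $\Z/2$. Let $\V_G$ be the local system on $S^3\setminus G$ with fiber $\FF_3$, on which a loop acts by $-1$ if its linking number is odd, and trivially otherwise. Set
\[
\beta(G):=\dim_{\FF_3}H_2(S^3\setminus G;\V_G).
\]
If $G$ is the mod $2$ boundary of a family of disks, which may cross each other, then the linking number is the parity of the number of intersections with these disks. In that case $\V_G$ arises from the constant system by cutting along the disks and regluing with the factor $-1$.

The next lemma is a homological version of the arguments in \cite{Lick,BZ,Ben}.

\begin{lemma}\label{lem:morse}
Let $\Sigma$ be a triangulation of $S^3$, and let $G$ be an even subgraph of $\Sigma$ with $n$ vertices. Every acyclic matching on $\Sigma$ has at least $\beta(G)-n$ critical edges that do not belong to $G$.
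\end{lemma}

\begin{proof}
The dual cells of the faces outside $G$ form a regular cell complex $U$, which is a deformation retract of $S^3\setminus G$. Its $2$-cells correspond to the edges outside $G$. The matched pairs with both faces outside $G$ give an acyclic matching on $U$. A $2$-cell of $U$ is critical only if the corresponding edge is critical in $\Sigma$ or is matched with a vertex of $G$. So if there are $c$ critical edges outside $G$, then $U$ is homotopy equivalent to a CW complex with at most $c+n$ two-dimensional cells. As $\V_G$ has rank one, $\beta(G)\le c+n$.
\end{proof}

\section{Geodesic graphs with large twisted homology}\label{sec:graph}

In this section we construct geodesic graphs $G$ for which $\beta(G)$ is quadratic in the number of vertices (Theorem~\ref{thm:graph}). The coordinates $x_i$ of $\R^4$ and the unit vectors $e_i$ are indexed by $i\in\Z/4$.

\begin{definition}[Arcs, cores and bands]
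Let $i\in\Z/4$, and let $\eps_1,\eps_2,\eps_3\in\{\pm1\}$. The line
\[
x_{i+1}=4\eps_1,\qquad x_{i+2}=2\eps_2,\qquad x_{i+3}=\eps_3
\]
projects to an open half of a great circle, whose ends are the \emph{poles} $\pm e_i$. We call it an \emph{arc of type $i$}. Its \emph{core} is the part where $|x_i|\le8$. For a small $\delta>0$, the \emph{band} of the arc is the closure of the projection of the strip
\[
x_{i+1}=4\eps_1,\qquad x_{i+2}=2\eps_2,\qquad |x_{i+3}-\eps_3|\le\delta .
\]
It is a thin lune, bounded by two half circles that we call its \emph{rims}. There are $32$ arcs in all. The union of the $64$ rims is denoted by $\Gamma$.
\end{definition}

As the next lemma shows, each core ends in the interior of two other cores. Systems of arcs with this property have been studied on $S^2$, in connection with visibility in polyhedra, by Viglietta \cite{Vig}.

\begin{lemma}\label{lem:cross}
Let $\delta$ be small. Away from the poles, two bands meet only near an endpoint of the core of one of them. Each endpoint of a core of type $i$ lies on exactly one other arc. That arc has type $i-1$, and the point has parameter $x_{i-1}=\pm\frac12$ on it.

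Each of these $64$ points has a neighborhood $Q\cong[-3,3]^3$, with coordinates $(X,Y,Z)$, that meets only these two bands, and in which
\begin{compactitem}
\item the band of type $i$ is $\{Y=0,\ |Z|\le1\}$, and its core lies on the side $X\le0$;
\item the band of type $i-1$ is $\{X=0,\ |Y|\le1\}$.
\end{compactitem}
The cubes $Q$ are pairwise disjoint, and they shrink to points as $\delta\to0$.
\end{lemma}

\begin{proof}
Bands of the same type are separated by the signs of their coordinates. The ratio $|x_{i+3}/x_{i+1}|$ is close to $\frac14$ on a band of type $i$ and close to $4$ on a band of type $i+2$, so such bands are disjoint.

It remains to compare types $i$ and $i-1$. After multiplication by $2$, the strips of type $i-1$ are given by
\[
|x_i|=8,\qquad |x_{i+1}|=4,\qquad \bigl||x_{i+2}|-2\bigr|\le2\delta,
\]
with $x_{i+3}=x_{i-1}$ arbitrary. Now the strips of both types lie in the hyperplanes $|x_{i+1}|=4$, which project injectively to $S^3$. So the arcs meet exactly at the points
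\[
(x_i,x_{i+1},x_{i+2},x_{i+3})=(\pm8,\pm4,\pm2,\pm1),
\]
and the bands meet only near these points. Undoing the factor $2$ gives the parameter $\pm\frac12$. The whole configuration is invariant under changes of sign, so we may take all signs positive. In the chart $x_{i+1}=4$, the coordinates
\[
X=\frac{x_i-8}{\delta},\qquad Y=\frac{x_{i+2}-2}{2\delta},\qquad Z=\frac{x_{i+3}-1}{\delta}
\]
are as required.
\end{proof}

So in each cube the band of type $i$ passes through the interior of the band of type $i-1$. We call these the \emph{inner} and the \emph{outer} band of the cube. Along each core there are four cubes, at the parameters $-8,-\frac12,\frac12,8$. The band of that core is inner in the first and last cube, and outer in the other two.

\begin{lemma}\label{lem:cycle}
For small $\delta$ there are a $2$-cycle $z$ in $S^3\setminus\Gamma$ with coefficients in $\V_\Gamma$, and a path $\alpha$ with both ends on $\Gamma$, such that $\alpha$ meets the support of $z$ in exactly one point. It does so transversally, in a sheet whose coefficient is nonzero. Given a neighborhood of the union of the cores, both $z$ and $\alpha$ can be chosen inside it once $\delta$ is small enough.
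\end{lemma}

\begin{proof}
The cycle $\Gamma$ is the mod $2$ boundary of the bands. So we may write the coefficients of chains as elements of $\FF_3$ on the complement of the bands, with the rule that the two sides of a band are identified by the factor $-1$.

We first work in one cube $Q$, ignoring boundary terms that lie in $\partial Q$. Let $\gamma$ be the boundary of the rectangle $\{|Y|\le\frac12,\ |Z|\le2\}$. Put
\[
\gamma_a:=\{a\}\times\gamma,\qquad N[a,b]:=[a,b]\times\gamma .
\]
The tubes $N[a,b]$ surround the inner band. The outer band is surrounded by the tube
\[
\partial\bigl([-1,1]\times[-2,2]\bigr)\times[-3,3].
\]
Let $W$ be this tube, with the two open rectangles bounded by $\gamma_{-1}$ and $\gamma_1$ removed. The surface $W$ misses both bands. The tubes $N[a,b]$ miss the inner band. They can meet the outer band only in $\gamma_0$, which lies in the interior of that band. In particular, all these surfaces miss $\Gamma$.

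Fix an orientation of $S^3$, and orient each tube by the normal pointing away from the band that it surrounds. Orient $\gamma$ so that $\partial N[a,b]=\gamma_a-\gamma_b$ with constant coefficients. With constant coefficients, $W-N[-1,1]$ bounds the region between the two tubes. Hence
\[
\partial W=\gamma_{-1}-\gamma_1,\qquad \partial N[-3,-1]=-\gamma_{-1}.
\]
These two formulas also hold with twisted coefficients, since the surfaces involved miss the bands. Because of the change of sign across the outer band, the two terms at $\gamma_0$ cancel in
\[
\partial\bigl(N[-1,0]-N[0,1]\bigr)=\gamma_{-1}+\gamma_1 .
\]
Therefore the twisted chain
\[
z_Q:=W+N[-1,0]-N[0,1]-N[-3,-1]
\]
satisfies
\[
\partial z_Q=(\gamma_{-1}-\gamma_1)+(\gamma_{-1}+\gamma_1)+\gamma_{-1}=3\gamma_{-1}=0 .
\]

The chain $z_Q$ reaches $\partial Q$ in three tubes. Two of them surround the outer band and have coefficient $1$. The third surrounds the inner band, on the side of its core, and has coefficient $-1$. Multiply $z_Q$ by $(-1)^{i-1}$, where $i$ is the type of the inner band. Then, in all cubes, each tube that reaches $\partial Q$ around a band of type $j$ has coefficient $(-1)^j$.

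The four cubes along a core of type $j$ leave three gaps, and in these gaps the band meets no other band. Bridge each gap by a thin tube around the band that misses all bands. Orient it by the same rule, and give it the coefficient $(-1)^j$. The sum of all the pieces is the cycle $z$.

For $\alpha$ we take, in any one cube, the polygonal path
\[
(0,1,\tfrac52)\ \longrightarrow\ (2,1,\tfrac52)\ \longrightarrow\ (2,0,1).
\]
It starts on a rim of the outer band and ends on a rim of the inner band. It meets the support of $z$ only at the point $(1,1,\frac52)\in W$. Finally, the cubes and tubes can be taken arbitrarily close to the cores as $\delta\to0$.
\end{proof}

To fit our graphs into the boundary of a simplex, we need one more property. Define
\[
\pi\colon\R^4\to\R^2,\qquad \pi(x):=(x_1+x_3,\ x_2+x_4).
\]
The three closed rays in $\R^2$ spanned by $(1,0)$, $(0,1)$ and $(-1,-1)$ will be called \emph{walls}.

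\begin{definition}[Adapted graphs]
A geodesic graph is \emph{adapted} if each edge is the projection of a segment whose image under $\pi$ misses the origin, has its endpoints off the walls, and crosses the union of the walls exactly once.
\end{definition}

\begin{theorem}\label{thm:graph}
For every even $m\ge2$ there is an adapted geodesic graph $G$ in $S^3$ with $128m$ vertices, all of degree $m$, such that $\beta(G)\ge m^2$.
\end{theorem}

\begin{proof}
The proof has four steps.

\smallskip\noindent\emph{Step 1: Disjoint copies.}
Choose diagonal $4\times4$ matrices $A_1,\dots,A_m,B_1,\dots,B_m$ whose diagonal entries lie in $[1,2]$ and are algebraically independent over $\mathbb Q$. Put
\[
\Lambda_{st}:=\tfrac12(A_s+B_t),\qquad 1\le s,t\le m.
\]
Applying $\Lambda_{st}$ to the arcs, bands, $z$ and $\alpha$ gives $m^2$ copies of the configuration, all with the same poles.

Arcs from different copies are disjoint. Indeed, on an original arc of type $i$, the ratio of any two coordinates other than $x_i$ is a power of $2$, up to sign. Given two arcs, of types $i$ and $j$, pick distinct indices $k,l\notin\{i,j\}$. A common point of their images under $\Lambda_{st}$ and $\Lambda_{s't'}$ would give
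\[
(\Lambda_{st})_{kk}\,(\Lambda_{s't'})_{ll}=2^r\,(\Lambda_{st})_{ll}\,(\Lambda_{s't'})_{kk}
\]
for some $r\in\Z$. By algebraic independence, this forces $(s,t)=(s',t')$.

The cores are compact and contain no pole. So we can fix $\delta<\frac12$ so small that the supports of $z_{st}:=\Lambda_{st}z$ and $\alpha_{st}:=\Lambda_{st}\alpha$ miss the bands, cycles and paths of all other copies. Let $\Gamma^*$ be the mod $2$ sum of the rims of all copies. It bounds the sum of all the bands. Hence each $z_{st}$ is a cycle with coefficients in $\V_{\Gamma^*}$.

\smallskip\noindent\emph{Step 2: Replacing rims by edges.}
Each of the $64$ original rims is the closure of the projection of a line $c+\R e_i$, with $c_i=0$. For each such line and a large number $R$, introduce the $2m$ vertices
\[
A_sc+Re_i\quad(1\le s\le m),\qquad B_tc-Re_i\quad(1\le t\le m),
\]
and join each vertex of the first kind to each vertex of the second kind. The segment with indices $(s,t)$ consists of the points
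\begin{equation}\label{eq:segment}
\Lambda_{st}c+\tau e_i+\frac{\tau}{2R}(A_s-B_t)c,\qquad |\tau|\le R.
\end{equation}
The last summand has norm $O(|\tau|/R)$, while the sum of the first two has norm at least $\max(1,|\tau|)$. So, as $R\to\infty$, the projection of this segment converges in the Hausdorff metric to the corresponding rim of the copy $(s,t)$. Its endpoints converge to the poles.

Choose $\rho>0$ so small that the $\rho$-neighborhood of each rim is an open ball that misses all the cycles $z_{st}$. Fix $R>20$ so large that each edge has Hausdorff distance less than $\rho$ from its rim, and its ends have distance less than $\rho$ from the respective poles.

\smallskip\noindent\emph{Step 3: Walls and general position.}
One coordinate of $\pi$ is $x_{i+1}+x_{i+3}$. Along the segment~\eqref{eq:segment} we have $4\le|x_{i+1}|\le8$ and $|x_{i+3}|\le3$. So this coordinate has constant sign, and its absolute value lies between $1$ and $11$. The other coordinate of $\pi$ is $x_i+x_{i+2}$. It runs from a value below $-16$ to a value above $16$.

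Thus the image of the segment lies in an open half-plane bounded by a coordinate axis. Each of these four half-planes meets exactly one wall, and the endpoints of the image lie on opposite sides of that wall. So every edge satisfies the condition in the definition of adapted graphs.

This condition and the conditions of Step~2 are open. We may therefore perturb the $128m$ vertices so that any four of them are linearly independent. Then edges meet only in common endpoints. We obtain an adapted geodesic graph $G$, which is a disjoint union of $64$ copies of $K_{m,m}$.

\smallskip\noindent\emph{Step 4: Homology.}
Join each vertex of $G$ to the nearby pole by a short geodesic. An edge of $G$, its rim, and the two short geodesics at its ends form a loop that is null-homotopic in the $\rho$-neighborhood of the rim. Sum these loops over all edges. Each short geodesic occurs $m$ times, and $m$ is even. So $G$ and $\Gamma^*$ are homologous mod $2$ inside the $\rho$-neighborhood of the rims. Outside this neighborhood the systems $\V_G$ and $\V_{\Gamma^*}$ are therefore isomorphic, and each $z_{st}$ defines a class in $H_2(S^3\setminus G;\V_G)$.

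Extend $\alpha_{st}$ at both ends, inside the $\rho$-neighborhood of the rims, until it reaches $G$. Then keep only the open piece between two consecutive visits to $G$ that contains the crossing with $z_{st}$. This piece is a locally finite $1$-cycle of $S^3\setminus G$ with coefficients in $\V_G$. Its intersection number with $z_{s't'}$ is nonzero if $(s',t')=(s,t)$, and zero otherwise. Hence the $m^2$ classes $[z_{st}]$ are linearly independent.
\end{proof}

\section{Subdivisions of the simplex}\label{sec:simplex}

We now realize the graph of Theorem~\ref{thm:graph} in the link of an interior vertex of a subdivided $4$-simplex. We must do this in such a way that all other edges of the link lie on the boundary, where a relative collapse cannot use them. Throughout, $G$ is the graph of Theorem~\ref{thm:graph}, and $o$ is the origin of $\R^4$.

\begin{lemma}\label{lem:simplex}
There is a $4$-simplex $\Delta$ with $o$ in its interior, and a facet $F$ of $\Delta$, such that the radial projection of $G$ to $\partial\Delta$ has the following properties.
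\begin{compactenum}[\rm (a)]
\item It misses $F$.
\item Each edge becomes a path $[b,p]\cup[p,c]$. Here $b$ and $c$ lie in the relative interiors of two different facets, and $p$ lies in the relative interior of their common triangle.
\end{compactenum}
\end{lemma}

\begin{proof}
Consider the linear functions $h_1=u+v$, $h_2=v-2u$ and $h_3=u-2v$ of $(u,v)\in\R^2$. Their sum is zero, and their maximum is positive away from the origin. The three regions in which a single one of them is largest are the three open sectors between the walls. For $\eta>0$ put
\[
f_k:=h_k\circ\pi-\eta(x_3+x_4)\quad(k=1,2,3),\qquad f_4:=\eta x_3,\qquad f_5:=\eta x_4 .
\]
These five functions span the dual of $\R^4$, and $f_1+f_2+f_3+3f_4+3f_5=0$. So
\[
\Delta:=\{x\in\R^4: f_k(x)\le1\text{ for }k=1,\dots,5\}
\]
is a simplex with $o$ in its interior. The ray through $x$ meets the facet $\{f_k=1\}$ exactly when $f_k(x)$ is maximal among the five values.

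Since $G$ is compact and misses $\ker\pi$, the function $\max_k h_k\circ\pi$ has a positive lower bound on the unit vectors of $G$. So for small $\eta$, neither $f_4$ nor $f_5$ is maximal at any point of $G$. Let $F$ be the facet $\{f_5=1\}$; then (a) holds. For $k,l\le3$ we have $f_k-f_l=(h_k-h_l)\circ\pi$, so (b) follows because $G$ is adapted.
\end{proof}

From now on we place the vertices of $G$ on $\partial\Delta$. We call $p$ the \emph{crossing point} of the edge $bc$. The next lemma is in the spirit of Bing's results on extending triangulations without subdividing them \cite[Ch.~I]{Bing83}. We give a direct proof.

\begin{lemma}\label{lem:boundary}
There is a linear subdivision $\Sigma_0$ of $\partial\Delta$ with the following properties.
\begin{compactenum}[\rm (a)]
\item The facet $F$ is a face of $\Sigma_0$.
\item For each edge $bc$ of $G$, the crossing point $p$ is a vertex of $\Sigma_0$. Its link is $\{b,c\}\ast\partial t$, where $\{b,c\}$ denotes two isolated vertices and $t$ is a small triangle around $p$.
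\item No two crossing points are adjacent in $\Sigma_0$.
\end{compactenum}
\end{lemma}

\begin{proof}
Let $bc$ be an edge of $G$. In the triangle of $\Delta$ that contains $p$, choose small triangles $t$ and $t'$ with $p\in\operatorname{int}t$ and $t\subset\operatorname{int}t'$. Triangulate $t'$ so that the star of $p$ is $p\ast\partial t$. Coning this triangulation from $b$ and from $c$ gives a triangulated \emph{spindle} in $\partial\Delta$. The paths of Lemma~\ref{lem:simplex} meet only in common endpoints, which they leave in different directions. So if the triangles $t'$ are small enough, the spindles meet only in vertices of $G$, and they miss $F$.

Next, attach to $F$ a thin collar in $\partial\Delta$ that misses the spindles. It consists of four triangular prisms, one in each of the other facets. Triangulate them compatibly and without new vertices.

Let $K$ be the complex formed by the spindles, the collar and $F$. Let $B\subset K$ consist of the boundaries of the spindles and the outer boundary of the collar. Choose a linear subdivision of $\partial\Delta$ in which each simplex of $K$ is a union of faces \cite[Ch.~2]{RS}. Keep only the part of it that triangulates the closure of $\partial\Delta\setminus|K|$. This part induces a subdivision of $B$.

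We extend the subdivision of $B$ to $K$, treating the simplices not in $B$ in order of increasing dimension. If the boundary of a simplex has been subdivided, we cone it from an interior point. Otherwise we leave the simplex as it is. The result is a linear subdivision $\Sigma_0$ of $\partial\Delta$.

A simplex of $K$ is left intact if none of its faces of positive dimension lies in $B$. This applies to $F$, and to all simplices of the complexes $p\ast\{b,c\}\ast\partial t$. So (a) and (b) hold. Property (c) follows, because the neighbors of $p$ are $b$, $c$ and the vertices of $t$.
\end{proof}

\begin{theorem}\label{thm:D}
For every even $m\ge2$ there is a linear subdivision $D$ of a $4$-simplex $\Delta$ with the following properties.
\begin{compactenum}[\rm (A)]
\item Some facet $F$ of $\Delta$ is a face of $D$.
\item The complex $D$ has exactly one interior vertex $o$. The link $\Sigma$ of $o$ contains an even graph $G$ with $128m$ vertices and $\beta(G)\ge m^2$.
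\item Every edge of $\Sigma$ that does not belong to $G$ lies in $\partial D$.
\end{compactenum}
\end{theorem}

\begin{proof}
We start from the subdivision $o\ast\Sigma_0$ of $\Delta$, and perform one flip for each edge $bc$ of $G$.

The crossing point is of the form $p=\lambda b+\mu c$ with $\lambda,\mu>0$. The open segment between $b$ and $c$ lies in the interior of $\Delta$, whereas $p\in\partial\Delta$. Hence $\lambda+\mu>1$. So $o,b,p,c$ are the vertices of a planar convex quadrilateral $q$, with diagonals $op$ and $bc$.

By Lemma~\ref{lem:boundary}(b), the star of the edge $op$ is
\[
op\ast\{b,c\}\ast\partial t .
\]
This is the join of $\partial t$ with the triangulation of $q$ by the diagonal $op$. Replace it by
\[
bc\ast\{o,p\}\ast\partial t ,
\]
the join of $\partial t$ with the other triangulation of $q$. Both complexes triangulate the ball $q\ast\partial t$, and they agree on its boundary $\partial q\ast\partial t$. By Lemma~\ref{lem:boundary}(c), the stars belonging to different crossing points have disjoint interiors. So all the flips can be made at once. They produce a linear subdivision $D$ of $\Delta$ with $\partial D=\Sigma_0$ and with $o$ as its only interior vertex. This gives (A).

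The link $\Sigma$ of $o$ arises from $\Sigma_0$ by replacing each complex $p\ast\{b,c\}\ast\partial t$ with $bc\ast\partial t$. The only new edges are the segments $bc$, which gives (C). Radial projection identifies $\Sigma$ with a geodesic triangulation of $S^3$, and it takes the new edges to the edges of $G$. So (B) follows from Theorem~\ref{thm:graph}.
\end{proof}

\begin{cor}\label{cor:count}
Let $D$ be as in Theorem~\ref{thm:D}. Let $C$ be a simplicial complex containing $D$, with $\Lk(o,C)=\Sigma$. For every acyclic matching on $C$, there are at least $m^2-128m$ edges $e$ of $\Sigma\cap\partial D$ such that the triangle $o\ast e$ is either critical or matched with $e$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{lem:morse} to the matching on $\Sigma$ given by Lemma~\ref{lem:link}. The critical edges outside $G$ lie in $\partial D$ by (C).
\end{proof}

\subsection*{Hudson's problem}

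We can now prove the results stated in the introduction.

\begin{theorem}\label{thm:hudson}
For each $d\ge4$ there are a linear subdivision $D$ of the $d$-simplex $\Delta$ and a facet $F$ of $\Delta$, which is also a face of $D$, such that $D$ does not collapse to $\partial D-F$.
\end{theorem}

Since $\Delta$ collapses to $\partial\Delta-F$ in one step, this answers Problem~\ref{prb:hudson} in the negative. By Chillingworth's theorem, there is no counterexample of dimension less than $4$.

\begin{proof}
Let $d=4$, and take $D$ from Theorem~\ref{thm:D} with $m=130$, so that $m^2-128m>0$. A collapse of $D$ to $\partial D-F$ would give an acyclic matching in which every interior triangle is matched and no edge of $\partial D$ is matched. This contradicts Corollary~\ref{cor:count}.

For larger $d$ we take cones. If $D$ subdivides a simplex, then $w\ast D$ subdivides a simplex of one more dimension, and it leaves the facet $w\ast F$ undivided. The faces of $w\ast D$ outside $\partial(w\ast D)-w\ast F$ are exactly the faces $w\ast\sigma$ with $\sigma$ outside $\partial D-F$. So a collapse of $w\ast D$ to $\partial(w\ast D)-w\ast F$ would induce a collapse of $D$ to $\partial D-F$.
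\end{proof}

The same count shows that for no facet $\sigma$ of $D$ does $D-\sigma$ collapse to $\partial D$. In the terminology of \cite{Ben}, $D$ is not endo-collapsible, although $\sd D$ is \cite{AB}.

\begin{theorem}\label{thm:cone}
There is a constant $\kappa>0$ with the following property. There are $4$-dimensional simplicial cones $C_n$, with linear subdivisions $D_n$ whose numbers of faces $N_n$ tend to infinity, such that every acyclic matching on $D_n$ has at least $\kappa N_n$ critical triangles. In particular, $C_n$ is collapsible and $D_n$ is not.
\end{theorem}

\begin{proof}
Take $\Delta$, $F$ and $D$ from Theorem~\ref{thm:D} with $m=130$, and let $f$ be the number of edges of $\partial D$. Let $C_n$ be the cone over the join of four sets of $n$ points each. Assign the four sets to the four vertices of $F$, and the apex to the remaining vertex of $\Delta$. This identifies each of the $n^4$ facets of $C_n$ affinely with $\Delta$, and the identifications agree on common faces. Subdividing every facet like $D$ therefore gives a linear subdivision $D_n$ of $C_n$, with $O(n^4)$ faces.

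Since $F$ is not subdivided, each edge of $\partial D$ lies in a face of $\Delta$ that omits some vertex of $F$. Such an edge has at most $n^3$ copies in $D_n$. So the boundaries of the $n^4$ copies of $D$ contain at most $fn^3$ edges altogether.

Fix an acyclic matching on $D_n$. By Corollary~\ref{cor:count}, each copy of $D$ has an interior triangle that is either critical or matched with one of these edges. Interior triangles of different copies are distinct, and each edge is matched at most once. Hence at least $n^4-fn^3$ triangles are critical. For $n\ge2f$, this number is at least $n^4/2$.
\end{proof}

\begin{theorem}\label{thm:fan}
For each $k$ there is a geodesic triangulation of $S^3$ on which every acyclic matching has at least $k$ critical edges.
\end{theorem}

\begin{proof}
Choose an even $m$ with $m^2-128m\ge k$. Take the radial projection of the link $\Sigma$ in Theorem~\ref{thm:D}, and apply Lemma~\ref{lem:morse}.
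\end{proof}

For $k\ge1$, this sphere is not collapsible after the removal of any facet. By \cite{BZ}, it is therefore not locally constructible. So Chillingworth's theorem has no analogue for geodesic triangulations of the whole $3$-sphere.

\begin{remark}\label{rem:coll}
The complex $D$ of Theorem~\ref{thm:D} is collapsible. The link of a crossing point $p$ in $D$ is the cone $bc\ast\partial t$, so the crossing points can be collapsed away one at a time. What remains is the cone $o\ast\Sigma$. By Corollary~\ref{cor:count}, however, every collapse of $D$ to a point must remove at least $m^2-128m$ boundary edges together with interior triangles.
\end{remark}

{\small
\begin{thebibliography}{99}

\bibitem{AB} K.~Adiprasito and B.~Benedetti, \emph{Barycentric subdivisions of convex complexes are collapsible}, Discrete Comput. Geom. \textbf{64} (2020), 608--626.

\bibitem{Ben} B.~Benedetti, \emph{Discrete Morse theory for manifolds with boundary}, Trans. Amer. Math. Soc. \textbf{364} (2012), 6631--6670.

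\bibitem{BZ} B.~Benedetti and G.~M.~Ziegler, \emph{On locally constructible spheres and balls}, Acta Math. \textbf{206} (2011), 205--243.

\bibitem{Bing64} R.~H.~Bing, \emph{Some aspects of the topology of $3$-manifolds related to the Poincar\'e conjecture}, Lectures on Modern Mathematics, Vol.~II, Wiley, 1964, 93--128.

\bibitem{Bing83} R.~H.~Bing, \emph{The Geometric Topology of $3$-Manifolds}, Amer. Math. Soc. Colloq. Publ. \textbf{40}, 1983.

\bibitem{Chari} M.~K.~Chari, \emph{On discrete Morse functions and combinatorial decompositions}, Discrete Math. \textbf{217} (2000), 101--113.

\bibitem{Chil} D.~R.~J.~Chillingworth, \emph{Collapsing three-dimensional convex polyhedra}, Proc. Cambridge Philos. Soc. \textbf{63} (1967), 353--357; correction, ibid. \textbf{88} (1980), 307--310.

\bibitem{Forman} R.~Forman, \emph{Morse theory for cell complexes}, Adv. Math. \textbf{134} (1998), 90--145.

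\bibitem{Hudson} J.~F.~P.~Hudson, \emph{Piecewise Linear Topology}, W.~A.~Benjamin, New York, 1969.

\bibitem{Kirby} R.~Kirby (ed.), \emph{Problems in low-dimensional topology}, Geometric Topology (Athens, GA, 1993), AMS/IP Stud. Adv. Math. \textbf{2}, 1997.

\bibitem{Lick} W.~B.~R.~Lickorish, \emph{Unshellable triangulations of spheres}, European J. Combin. \textbf{12} (1991), 527--530.

\bibitem{RS} C.~P.~Rourke and B.~J.~Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\bibitem{Vig} G.~Viglietta, \emph{A theory of spherical diagrams}, Computing in Geometry and Topology \textbf{2} (2023).

\end{thebibliography}
}

\end{document}
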